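\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\im}{Im}

\title[Torelli theorem for $(2,3)$-threefolds]{On the theta function and the
Torelli theorem for $(2,3)$-threefolds in $\PP^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth intersection of a quadric and a cubic in $\PP^5$ is
determined by its principally polarized intermediate Jacobian. The main tool is
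a differential equation of KP type for the theta function, which we establish
for five families of Fano threefolds, including $(2,2)$-threefolds in
$\PP^2\times\PP^2$. We combine it with the expansion of the theta function at a
point of multiplicity six and with bigraded Jacobian rings.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the period map of smooth complex complete
intersections of a quadric and a cubic in $\PP^5$, which we call
$(2,3)$-threefolds. They are the prime Fano threefolds of genus $4$. They depend
on $34$ moduli and their intermediate Jacobians lie in $\mathcal A_{20}$.

A Torelli theorem valid for all smooth members is classical for cubic threefolds
(\cite{CG}), quartic double solids (\cite{Vo88}, \cite{De90}) and intersections
of three quadrics (\cite{De89}). The proofs rest on a description of the theta
divisor by curves on the threefold or by Prym theory. Generic Torelli theorems
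hold for $(2,2)$-threefolds in $\PP^2\times\PP^2$ (\cite{Ve}), quartic
threefolds and sextic double solids (\cite{Do}, \cite{Vo26}). For
$(2,3)$-threefolds the period map is known to be an immersion (\cite{Fl86}), but
to our knowledge its injectivity was open. Beauville showed in \cite{Be77} that
the general intermediate Jacobian is not a product of Jacobians; the same
statement for all smooth members is listed as open in \cite{Zh}.

Our main result settles both questions.

\begin{thm}\label{main}
Let $X$, $X'$ be smooth $(2,3)$-threefolds. If $JX$ and $JX'$ are isomorphic as
principally polarized abelian varieties, then $X\cong X'$. Moreover, $JX$ is
indecomposable and is not the Jacobian of a curve.
\end{thm}

By \cite{CG}, it follows that no smooth $(2,3)$-threefold is rational, and that
two of them are birational only if they are isomorphic.

Colombo, Frediani, Naranjo and Pirola \cite{CFNP} used a bigraded Jacobian ring
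to study the first and second order geometry of the locus of $(2,2)$-threefolds
in $\mathcal A_9$. Such information concerns a branch of the period map, and so
it cannot exclude that two branches meet. We show that the Jacobian ring already
constrains the theta function of a single intermediate Jacobian.

Let $X$ be a Fano threefold and $\T=T_0JX$, so that
$\T^*=H^{2,1}(X)=H^1(T_X\otimes\omega_X)$. A section $l\in H^0(\omega_X^{-1})$
defines by cup product the Donagi--Markman cubic
\[
c_l\in \Sym^3\T,\qquad c_l(A_1,A_2,A_3)=l\,A_1A_2A_3\in H^3(\omega_X)=\C .
\]
For $P\in\Sym\T$ and functions $\varphi,\psi$ on $\T$ we use Hirota's notation
\[
(P(D)\,\varphi\cdot\psi)(x)=P(\partial_{x'})\big(\varphi(x+x')\psi(x-x')\big)\big|_{x'=0}.
\]

\begin{thm}\label{hirota}
Let $X$ be a general sextic double solid, quartic threefold, $(2,3)$-threefold,
intersection of three quadrics in $\PP^6$, or $(2,2)$-threefold in
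$\PP^2\times\PP^2$, and let $l\in H^0(\omega_X^{-1})$ be general. For every
$v\in\T$ annihilating $l\cdot H^1(T_X\otimes\omega_X^2)$ there is a polynomial
$P_v$ of degree at most $2$ such that the theta function of $JX$ satisfies
\[
\big(c_l(D)D_v+P_v(D)\big)\,\theta\cdot\theta=0 .
\]
\end{thm}

To prove this we use the Lagrangian fibration formed by the intermediate
Jacobians of the threefolds containing a fixed K3 surface (\cite{DM}, \cite{IM},
\cite{Ma}, \cite{LSV}). We show that the characteristic curves of its theta
divisor project to straight lines, and the equation expresses this fact.

To deduce Theorem \ref{main}, we find a point of multiplicity six on the theta
divisor of every $(2,3)$-threefold $X$. It plays the role of the triple point
for cubic threefolds (\cite{Be82}). We then insert the expansion of $\theta$ at
this point into the equations coming from $X'$. This forces $X$ and $X'$ to have
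the same cubics $c_l$, and Donagi's symmetrizer method (\cite{Do}) concludes the
proof. For curves, the idea of deducing Torelli from the KP equation is due to
Dubrovin (\cite{Du}).

The paper is organized in the following way. Section 2 contains the algebra of
$(2,3)$-threefolds. Theorem \ref{hirota} is proved in section 3. In section 4 we
construct the point of multiplicity six, and in section 5 we prove the main
Theorem.

\section{$(2,3)$-threefolds in $\PP^5$}

Let $\dim V=6$, $S=\bigoplus S^b=\Sym V^*$, and let $X=\{Q=f=0\}\subset\PP(V)$
be smooth, with $Q\in S^2$, $f\in S^3$. We bigrade $S[y_1,y_2]$ by giving $V^*$,
$y_1$, $y_2$ the bidegrees $(0,1)$, $(1,-2)$, $(1,-3)$. Set $F=y_1Q+y_2f$. The
Jacobian ring is (see \cite{Ko})
\[
R=\bigoplus R^{a,b}=S[y_1,y_2]/J,\qquad J=(Q,\ f,\ \partial_pF\ (p\in V)).
\]
We write $M^b=R^{1,b}$ and $M=\bigoplus M^b$. The bundle
$\widehat T=\ker(V\otimes\cO_X(1)\to N)$, where $N=\cO_X(2)\oplus\cO_X(3)$, is
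an extension of $T_X$ by $\cO_X$. Since the $\cO_X(b)$ have no intermediate
cohomology, $M^b=H^1(\widehat T(b))=H^1(T_X(b))$. In particular
\[
E:=M^{-1}=H^{2,1}(X),\qquad M^{-2}=\C y_1\oplus y_2V^*,\qquad M^{-3}=\C y_2 .
\]
Cup product gives a ring homomorphism $R\to\bigoplus H^a(\wedge^aT_X(b))$, hence
pairings $\langle\ ,\ \rangle:R^{2,b}\times M^{-2-b}\to H^3(\omega_X)=\C$.

\begin{lem}\label{duality}
\begin{enumerate}
\item The pairing is perfect for $b\le-2$.
\item If $H\subset V^*$ is a hyperplane, then $H\cdot M^b=M^{b+1}$ for $b\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
The resolution
$0\to\wedge^2\widehat T\to\wedge^2V(2)\to V(1)\otimes N\to\Sym^2N\to0$ gives
$R^{2,b}=H^2(\wedge^2\widehat T(b))$. Consider
$0\to T_X\to\wedge^2\widehat T\to\wedge^2T_X\to0$ and put $j=-b-1>0$. We have
$H^2(T_X(b))=H^1(\Omega^1_X(j))^*=0$. The map
$H^3(T_X(b))\to H^3(\wedge^2\widehat T(b))$ is injective: its dual is the
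contraction $\iota$ with the Euler field on the cone over $X$, and every
$\xi\in H^0(\Omega^1_X(j))$ equals $\iota(d\xi)/j$. So
$R^{2,b}=H^2(\wedge^2T_X(b))$, and (1) is Serre duality.

Let $p$ be the base point of $H$. In positive degree $M/HM$ is the quotient of
$\C y_1\oplus\C y_2$ by the $\partial_iF(p)$, $Q(p)y_j$ and $f(p)y_j$. It
vanishes because $X$ is smooth.
\end{proof}

The multiplication $\Sym^2E\to R^{2,-2}$ is onto. So $M^0$ is a subspace of
$\Sym^2\T$, whose annihilator is the kernel of this multiplication. The
contraction of $c_l$ with $A\in E$ is $c_l(A)=lA\in M^0$, and these elements
span $M^0$. By Lemma \ref{duality}(1) with $b=-5$, the map $l\mapsto c_l$ is
injective.

\begin{lem}\label{symm}
Let $H\subset V^*$ have dimension $5$ or $6$, and let $b\le-1$. If
$\phi:H\to M^b$ is linear and $x\phi(x')=x'\phi(x)$ for all $x,x'\in H$, then
$\phi$ is the multiplication by a unique element of $M^{b-1}$.
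\end{lem}

\begin{proof}
Let $\bar S=S/(Q,f)$. We have $H^0(T_X(j))=H^0(\Omega^2_X(j+1))=0$ for $j\le1$
(\cite[Satz 8.11]{Fl81}). Hence
\[
0\to\bar S\to V\otimes\bar S(1)\to\bar S(2)\oplus\bar S(3)\to M\to0
\]
is exact in degrees $\le1$. By a diagram chase, it suffices that the Koszul
complex $\wedge^\bullet H^*\otimes\bar S$ be exact at $\wedge^iH^*\otimes\bar S$
for $i\le2$, and at $\wedge^3H^*\otimes\bar S^{j}$ for $j\le1$. Its $i$-th
cohomology is $\mathrm{Tor}^S_{\dim H-i}(\bar S,S/HS)$. The Koszul resolution of
$\bar S$ shows that $\mathrm{Tor}_k=0$ for $k\ge3$ and that $\mathrm{Tor}_2$
lives in degrees $\ge5$, whereas we only need it in degree $j+2\le3$.
\end{proof}

The space $E$ is the quotient of $y_2S^2\oplus y_1S^1$ by $y_2Q$ and the
$\partial_pF$. Therefore
\begin{equation}\label{T}
\T=\{(z,u)\in\Sym^2V\oplus V:\ Q(z)=0,\ \
\partial_pQ(u)+\partial_pf(z)=0\ \ \forall p\in V\}.
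\end{equation}
We view $z$ as a symmetric bilinear form on $V^*$, and we put $L=z(\T)$. There
are two cases.
\begin{itemize}
\item $Q$ is smooth. Then $z:\T\to L=Q^\perp$ is an isomorphism.
\item $Q$ has rank $5$ and vertex $o\in V$. Then $f(o)\ne0$,
$L=\langle Q,\partial_of\rangle^\perp$, and the kernel of $z$ is spanned by
$w=(0,o)$. Notice that $o^2\notin L$.
\end{itemize}
We define on $\T$ the polynomials of degrees $6$ and $7$
\[
\alpha=\det z,\qquad \beta=(\adj z)(u,u).
\]
For $\Pi\subset V^*$ we put $d_\Pi=\det(z|_\Pi)$ and
$\T_\Pi=\{(z,u)\in\T:\Pi\subset\ker z\}$.

\begin{lem}\label{planes}
Let $\Pi\subset V^*$ be a general subspace of dimension $2$ or $3$.
\begin{enumerate}
\item The map $z|_\Pi:\T\to\Sym^2\Pi^*$ is onto, and $\ker z=\Pi$ at a general
point of $\T_\Pi$.
\item The map $u|_\Pi:\T_\Pi\to\Pi^*$ is onto.
\item If $K\subset\T$ is a given subspace of codimension $\le7$ and
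$\dim\Pi=2$, then $z|_\Pi:K\to\Sym^2\Pi^*$ is onto.
\item $\alpha$ is irreducible, and $\partial_v\alpha=0$ only if $z(v)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Up to scalars, $L^\perp$ has finitely many elements of rank $\le4$, so it
meets $\Sym^2\Pi$ trivially. Moreover $z(\T_\Pi)$ has codimension $\le2$ in
$\Sym^2\Pi^\perp$, so it contains a nondegenerate element.

(2) Call $x=\partial_pQ\neq0$ \emph{special} if $p$ can be chosen with
$\partial_pf=\ell x+\kappa Q$, $\ell\in S^1$, $\kappa\in\C$. We claim that the
special $[x]$ form a set of dimension $\le1$. Otherwise, take a general point of
a larger family and replace $f$ by $f-\ell Q$, so that $\ell=0$ there.
Differentiating the relation, we find three independent vectors $\dot p$ with
$\partial_{\dot p}f\in(x,Q)$. The three remaining partials of $f$ have a common
zero on the threefold $\{x=Q=0\}$, and this is a singular point of $X$.

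We may assume $\dim\Pi=3$. If the map is not onto, then
$y_1x\in y_2\Pi V^*+J$ for some nonzero $x\in\Pi$. This means that
$x=\partial_pQ$ and that the plane $\PP(\Pi^\perp)$ lies on a quadric
$\partial_pf+\kappa Q$ of $\{x=0\}=\PP^4$. Special $x$ give at most $1+6$
parameters for $\Pi$. The planes on a nonzero quadric of $\PP^4$ depend on at
most $3$ parameters, and on at most one if the rank is $\ge3$. For fixed $x$ the
general quadric of our family has rank $\ge3$, as $Q|_{x=0}$ does. If $Q$ is
smooth, $[x]$ has $5$ parameters and the quadric has one, giving at most $5+3$.
If $Q$ is singular, $[x]$ has $4$ parameters and the quadric has two, giving at
most $4+4$. All these numbers are smaller than $\dim Gr(3,6)=9$.

(3) The annihilator $K'\subset S^2$ of $z(K)$ has dimension $\le9$. Suppose that
it meets every $\Sym^2\Pi$. An element of rank $2$ determines $\Pi$, and
$\dim Gr(2,6)=8$. So either $\PP(K')$ is a $\PP^8$ of quadrics of rank $\le2$,
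or $\{[x]:x^2\in K'\}$ meets every line, hence contains a hypersurface. But a
vector space of quadrics of rank $\le2$ has dimension $\le6$, and the squares of
the points of a hypersurface span at least $15$ dimensions.

(4) The space $\{z\in L:x\in\ker z\}$ has codimension $6$ in $L$, except for
finitely many $[x]$, where it has codimension $5$. So the hypersurface
$\{\alpha=0\}$ is irreducible. At a point where $\ker z=\Pi$ has dimension $2$,
the initial form of $\alpha$ is a nonzero multiple of $d_\Pi$, which has rank
$3$ by (1). Hence $\alpha$ is reduced, and $\partial_v\alpha=0$ implies
$z(v)|_\Pi=0$ for general $\Pi$.
\end{proof}

\section{The differential equation}

In this section $X$ belongs to any of the five families of Theorem \ref{hirota},
and $g=\dim JX$. Fix the general K3 surface $\Sigma=\{l=0\}$. The threefolds
containing $\Sigma$ as the divisor $\{t=0\}$ can be put in a normal form, given
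by the deformations of negative weight of the cone over $\Sigma$ (\cite{Pi}).
For $(2,3)$-threefolds it is
\[
Q=Q_0+t^2G_0,\qquad f=f_0+tG_2+t^2G_1+t^3G_0',
\]
where $\Sigma=\{Q_0=f_0=0\}\subset\PP^4$, the $G$'s are forms on $\PP^4$ of the
indicated degree, and $G_2$ lies in a fixed complement of $Q_0$. For the other
complete intersections the coefficient of $t^k$ runs in the same way over a
complement of the Jacobian ideal of $\Sigma$. For $(2,2)$-threefolds we have
$\Sigma=\{\ell=F_0=0\}$, and we take $\ell=tG_0$, $F_0+tG_{1,1}+t^2G_0'=0$ in
the cone over $\PP^2\times\PP^2$, with $G_{1,1}$ in a complement of $\ell$.

Giving weight $k$ to the coefficients of $t^k$, we get a family $X_b$
parametrized by a weighted projective space $B$ of dimension $g$. It has the
following properties.

\smallskip
(a) For general $b$, the Kodaira--Spencer map
$T_bB\to H^1(T_{X_b}(-\Sigma))=H^{2,1}(X_b)$ is an isomorphism, and it sends the
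directions of weight $\ge2$ into $t\cdot H^1(T_{X_b}\otimes\omega^2_{X_b})$.
Indeed, in the Jacobian ring it is the variation of the equations divided by
$t$.

(b) Every $X_b$ has rational singularities, so a resolution of $X_b$ has no
holomorphic $2$-forms. Indeed, $X_b$ is a Gorenstein Fano threefold which is
smooth along $\Sigma$, so its singularities are isolated. By \cite{Is}, such a
threefold has a non-rational singularity only if it is a cone. The cone over
$\Sigma$ occurs only when all the coefficients vanish.

(c) There is a smooth open set $B_1\subset B$, with complement of codimension
$\ge2$, over which the only degenerations are of Lefschetz type, with primitive
vanishing cycle. Let $\Delta$ be the discriminant, $\delta$ its degree, and
$\lambda$ the degree of the Hodge bundle $\mathcal E$ on $B_1$. Then
\begin{equation}\label{numbers}
\omega_B=\cO_B(-\lambda),\qquad \delta=6\lambda+12 .
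\end{equation}
To see this, substitute for each coordinate of weight $k$ a general binary form
of degree $k$. We get a curve of degree one in $B$, which avoids any given
subset of codimension $2$. It is a Lefschetz pencil with base locus $\Sigma$ on
a smooth Fano fourfold $W$ with $H^3(W,\mathbb Z)=0$. Here $W$ has the same
multidegree as $X$, or, in the last case, is a double cover of
$\PP^2\times\PP^2$. Counting Euler characteristics,
$\delta=\chi(W)+24-2\chi(X)$. By \cite{Zu}, $h^{3,1}(\mathrm{Bl}_\Sigma W)=
\chi(\mathcal E\otimes\omega_{\PP^1})$, that is, $\lambda=g+h^{3,1}(W)+1$. Now
\eqref{numbers} is read from the table.
\[
\begin{array}{l|c|l|c|c|c|c|c}
X&g&B&\chi(X)&\chi(W)&h^{3,1}(W)&\lambda&\delta\\ \hline
\text{double solid}&52&\PP(1^{18},2^{15},3^{10},4^6,5^3,6)&-100&526&70&123&750\\
\text{quartic}&30&\PP(1^{16},2^{10},3^4,4)&-56&188&21&52&324\\
(2,3)&20&\PP(1^{14},2^6,3)&-36&90&8&29&186\\
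(2,2,2)&14&\PP(1^{12},2^3)&-24&48&3&18&120\\
(2,2)&9&\PP(1^9,2)&-12&30&1&11&78
\end{array}
\]

(d) The general $JX_b$ is indecomposable, because the monodromy is irreducible
and generated by transvections. So its theta divisor is irreducible, hence
normal by \cite{EL}.
\smallskip

Let $U=B_1\setminus\Delta$ and let $\mathcal J\to U$ be the family of
intermediate Jacobians, with local period matrix $\tau$ and normalized fibre
coordinates $\zeta_i$. The local divisors $\{\theta=0\}$ glue, by translations
of order two, to a divisor $\Theta$ in a $\mathcal J$-torsor
$\pi:\mathcal P\to U$. Let $Y$ be a smooth projective compactification of the
smooth locus $Y^\circ$ of $\Theta$, with divisorial boundary, such that $\pi$
extends to $\pi:Y\to B$.

\begin{lem}\label{form}
There is a symplectic form $\sigma$ on $\mathcal P$, locally equal to
$\sum da_i\wedge d\zeta_i$, where $(da_i):T_U\to\mathcal E$ is the
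Kodaira--Spencer map. It stays symplectic on the semiabelian fibres over
$\Delta\cap B_1$. Its restriction to $Y^\circ$ extends holomorphically to $Y$
and vanishes on every subvariety of a fibre of $Y\to B$.
\end{lem}

\begin{proof}
We follow \cite[\S1.1]{LSV}. Let $\mathcal X\to U$ be the family of threefolds.
As shown there, the surjectivity of the Abel--Jacobi maps gives a cycle
$\mathcal Z\in CH^2(\mathcal J\times_U\mathcal X)_{\mathbb Q}$ inducing the
natural isomorphisms $H^3(X_b)\to H^1(JX_b)$. We can take it odd under $-1$. Let
$\sigma_\Sigma$ be a nonzero $2$-form on $\Sigma$ and put
$\sigma=(\mathcal Z|_{\mathcal J\times\Sigma})^*\sigma_\Sigma$. Being defined by
a correspondence, $\sigma$ and its pullbacks extend to all smooth
compactifications. In particular $\sigma$ is closed.

We have $\sigma=\mathcal Z^*\eta$, where $\eta\in H^1(\Omega^3_{\mathcal X})$ is
the coboundary of $\sigma_\Sigma$ in the residue sequence along
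$\Sigma\times U$. On $X_b$ the form $\sigma_\Sigma$ is the residue of a
logarithmic $3$-form $\Omega_b$. Hence $\eta|_{X_b}=0$, and the component of
$\eta$ in $\Omega^1_{U,b}\otimes H^1(\Omega^2_{X_b})$ is the contraction of
$\Omega_b$ with the Kodaira--Spencer class. So, after scaling,
$\sigma=\sum\xi_i\wedge d\zeta_i+\xi$, where $(\xi_i)$ is the Kodaira--Spencer
map and $\xi$ involves no $d\zeta_i$. Since $\sigma$ is closed and odd,
$\xi=-\sum\zeta_i\,d\xi_i$. Periodicity in $\zeta$ gives $d\xi_i=0$, so
$\xi_i=da_i$, and $\sum_i da_i\wedge d\tau_{ij}=0$. Thus $\sigma$ is invariant
under translations of order two. It defines a form on $\mathcal P$, equal to
half of its pullback by the doubling map $\mathcal P\to\mathcal J$.

As $\sigma$ extends over $\Delta$, so does the map $T_{B_1}\to\mathcal E$. By
(a) and \eqref{numbers} its determinant is a nonzero constant.

Finally, replace $Y$ by a smooth alteration $Y'$ over which the $X_b$ form a
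flat family containing $\Sigma\times Y'$, and extend the pullback of
$\mathcal Z$ to this family. Let $Y''$ be smooth and projective, mapping to a
fibre of $Y'\to B$. The refined pullback of the cycle to $Y''\times X_b$ lifts
to $Y''\times\widetilde X_b$, where $\widetilde X_b$ is a resolution. So
$\sigma|_{Y''}$ is induced by the Gysin image of $\sigma_\Sigma$ in
$H^{3,1}(\widetilde X_b)$. This group is zero by (b).
\end{proof}

The form $\Psi=\sigma^{g-1}\wedge\bar\sigma^{g-1}$ on $Y$ is closed and
semipositive, and $\dim Y=2g-1$. For a divisor $\Gamma$ on $Y$ put
$\deg\Gamma=\int_\Gamma\Psi$. This depends only on the class of $\Gamma$, and it
is $\ge0$ if $\Gamma$ is effective. The same positivity is used in \cite{Bo} for
the Beauville--Bogomolov form. We call a prime divisor \emph{null} if its degree
is zero, that is, if $\sigma^{g-1}$ vanishes on it. Put
$d_0=\deg\pi^*\cO_B(1)$. The kernel of $\sigma|_{Y^\circ}$ is generically
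transverse to the fibres of $\pi$, so $d_0>0$.

\begin{prop}\label{negative}
We have $\deg K_Y\le(\lambda-\delta/6)\,d_0=-2d_0$.
\end{prop}

\begin{proof}
\emph{Step 1: the boundary.} If $\dim\pi(\Gamma)\le g-2$, then $\Gamma$ is null,
because $\sigma$ vanishes on the fibres of $\Gamma\to\pi(\Gamma)$. Over $B_1$ we
complete $\mathcal P$ by Mumford's rank one degenerations (\cite{Mu}). The total
space is smooth and $\sigma$ extends to it. So $\Gamma$ is also null if its
centre there has dimension $<2g-2$.

Near $\Delta$ choose a symplectic basis such that $q=e^{2\pi i\tau_{11}}$ is an
equation of $\Delta$, and a characteristic with $n_1\in\frac12+\mathbb Z$ in the
theta series. Then $q^{-1/8}\theta$ is holomorphic on the semiabelian family and
cuts reduced divisors on the fibres $q=0$. These are dense in the fibres of the
closure of $\Theta$. By (d), this closure is smooth in codimension one.
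Therefore the boundary divisors that are not null are components $\Gamma_j$ of
$\{q=q^{-1/8}\theta=0\}$. They have multiplicity one in $\pi^*\Delta$, so
$\sum\deg\Gamma_j=\delta d_0$.

\emph{Step 2: the metric.} By adjunction $K_{Y^\circ}=\cO(\Theta)|_{Y^\circ}$.
Write $\zeta=x+\tau x'$ with $x,x'$ real, and put
$|\theta|_0=|\theta|\exp(-\pi\,{}^tx'(\im\tau)x')$. The usual metric
$\|\theta\|=(\det\im\tau)^{1/4}|\theta|_0$ on $\cO(\Theta)$ has curvature
$\omega_\Theta+\frac12\omega_H$. Here $\omega_\Theta=\sum dx_i\wedge dx_i'$,
$\omega_H$ is the curvature of the Hodge metric on $\det\mathcal E$, and both
are semipositive. The logarithm of the norm of an algebraic frame grows at most
logarithmically at the boundary of $Y$. For the Hodge metric this follows from
the nilpotent orbit theorem, and for the invariant metric from Tate's limit
argument (see \cite[\S6.1]{YZ}). So the metric extends with positive curvature
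to a twist of $K_Y$ by the boundary. By the support theorem, $c_1(K_Y)$ is
represented by the extension by zero of $\omega_\Theta+\frac12\omega_H$ plus a
real combination of boundary divisors. Along $\Gamma_j$ a generator of $K_Y$ has
norm $|q|^{1/8}$ up to powers of $|\log|q||$, so the coefficient of $\Gamma_j$
is $-1/8$. Thus
\begin{equation}\label{degK}
\deg K_Y=\int_{Y^\circ}\big(\omega_\Theta+\tfrac12\omega_H\big)\wedge\Psi-\frac\delta8\,d_0 .
\end{equation}

\emph{Step 3: the integrals.} A semipositive singular metric on
$\cO_{B_1}(k)$, $k\in\mathbb Q$, extends to $B$. So its curvature $\Xi$
satisfies $\int_{Y^\circ}\pi^*\Xi\wedge\Psi\le kd_0$. In particular
$\int_{Y^\circ}\omega_H\wedge\Psi\le\lambda d_0$.

Let $\mathsf h=\int\log|\theta|_0\,dx\,dx'$ be the mean value on the fibres.
Since $\omega_\Theta^{g+1}=0$, the Poincar\'e--Lelong formula gives
\[
\Xi:=dd^c\mathsf h=\pi_*\big([\Theta]\wedge\omega_\Theta^g/g!\big)\ge0 .
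\]
Both $\sigma$ and $\omega_\Theta$ are expressed in the forms $da_i$ and
$(dx+\tau dx')_i$ and their conjugates, with coefficients constant on the
fibres. Hence $\omega_\Theta\wedge\Psi=\pi^*\nu\wedge\omega_\Theta^g/g!$ on
$\mathcal P$, for a $(g-1,g-1)$-form $\nu$ on $U$. As $[\Theta]$ and
$\omega_\Theta$ are cohomologous on the fibres, also
$\pi_*([\Theta]\wedge\Psi)=\nu$. It follows that
\[
\int_{Y^\circ}\omega_\Theta\wedge\Psi=\int_U\nu\wedge\Xi=\int_{Y^\circ}\pi^*\Xi\wedge\Psi .
\]
By the transformation formula, $\mathsf h$ is the weight of a metric on
$\frac12\det\mathcal E$. It does not depend on the characteristic. Near
$\Delta$, the series with characteristic zero gives
$|\theta|_0\le C|q|^{{x_1'}^2/2}$ for $|x'_i|\le\frac12$. Integrating,
$\mathsf h\le\frac1{24}\log|q|+O(1)$. So $\Xi$ is the curvature on $U$ of a
semipositive metric on $\cO_{B_1}(\lambda/2-\delta/24)$. Now \eqref{degK} gives
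\[
\deg K_Y\le\Big(\frac\lambda2-\frac\delta{24}+\frac\lambda2-\frac\delta8\Big)d_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{hirota}]
Put $c_{ijk}=\frac1{4\pi \sqrt{-1}}\,\partial\tau_{jk}/\partial a_i$. By
Griffiths' formula for the differential of the period map, $c$ is a nonzero
multiple of $c_l$. We write $\theta_i=\partial\theta/\partial\zeta_i$ and sum
over repeated indices. By the heat equation, the kernel of $\sigma|_{Y^\circ}$
is generated by the Hamiltonian field
\[
\dot a_i=\theta_i,\qquad\dot\zeta_i=-c_{ijk}\theta_{jk}.
\]
Up to a constant, this is the derivation $\cO_Y\to K_Y$,
$h\mapsto dh\wedge\sigma^{g-1}$, which is holomorphic on all of $Y$.

Let $b_0,\dots,b_r$ be the coordinates of weight one on $B$. We can assume that
they define a morphism $Y\to\PP^r$. The pullback $\mathcal L$ of $\cO(1)$
differs from $\pi^*\cO_B(1)$ by null divisors, so it has degree $d_0$. The
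Wronskians of two and of three of the $b_j$ are sections of $K_Y+2\mathcal L$
and of $3K_Y+3\mathcal L$. By Proposition \ref{negative} the first bundle has
degree $\le0$ and the second has negative degree.

Let $h=b_j/b_0$ with $j\ge1$. Then $\dot h=\theta_v$, where
$v=(\partial h/\partial a_i)\in\T$, so $\dot h\not\equiv0$. Every component of
the divisor of $\dot h$ in $Y^\circ\cap\{b_0\ne0\}$ is null, which means that it
is tangent to the Hamiltonian field. Hence $\mu=\ddot h/\dot h$ is holomorphic
there. Since the Wronskians of order three vanish, $\mu$ does not depend on $j$.

With $h_{ij}=\partial^2h/\partial a_i\partial a_j$, we have on $\Theta$
\begin{align*}
\ddot h&=h_{ij}\theta_i\theta_j+c_{ijk}(\theta_i\theta_{jkv}-\theta_{iv}\theta_{jk}),\\
\tfrac12c(D)D_v\,\theta\cdot\theta&=-\theta_v\,c_{ijk}\theta_{ijk}
-3c_{ijk}(\theta_i\theta_{jkv}-\theta_{iv}\theta_{jk}),
\end{align*}
and $\frac12D_iD_j\,\theta\cdot\theta=-\theta_i\theta_j$. Therefore
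\[
\tfrac12\big(c(D)D_v+3h_{ij}D_iD_j\big)\,\theta\cdot\theta
=-\theta_v\,(c_{ijk}\theta_{ijk}+3\mu)\quad\text{on }\Theta .
\]
Restrict to a general fibre $\Theta_b$. The left side is a theta function of
order two, so the last factor is a section of $\cO_{\Theta_b}(\Theta_b)$ on the
smooth locus. By normality it extends, so it equals $\theta_{v'}$ for some
$v'\in\T$. Then $(c(D)D_v+3h_{ij}D_iD_j-D_vD_{v'})\,\theta\cdot\theta$ vanishes
on $\Theta_b$, and it is a constant multiple of $\theta^2$. By (a), the span of
the vectors $v$ obtained for $j=1,\dots,r$ contains the annihilator of
$l\cdot H^1(T_X\otimes\omega_X^2)$.
\end{proof}

\section{A point of multiplicity six}

We go back to $(2,3)$-threefolds. The cubic fivefold $yQ+f=0$ is singular at the
point where $y$ is the only nonzero coordinate, and $X$ parametrizes the lines
through this point. We first compute the initial form of the theta function of a
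smooth cubic fivefold, and then we specialize.

Let $\dim\widetilde V=7$. For $G\in\Sym^3\widetilde V^*$ put $C_G=\{G=0\}$ and
\[
\T_G=\{Z\in\Sym^2\widetilde V:\ \partial_pG(Z)=0\ \ \forall p\in\widetilde V\}.
\]
Now $\Delta$ denotes the discriminant of $G$, of degree $7\cdot2^6=448$. If
$C_G$ is smooth, the residues of $P\Omega/G^3$, with $P$ a quadric modulo the
partials of $G$, form $H^{3,2}(C_G)$. So $\T_G$ is the tangent space of the
intermediate Jacobian of $C_G$, a principally polarized abelian variety of
dimension $21$. By \cite[Th\'eor\`eme 4]{Be86}, the monodromy preserves a
quadratic refinement $\mathfrak q$ of the intersection form modulo $2$, and
$\mathfrak q=1$ on vanishing cycles. Let $\theta_G$ be the theta function with
characteristic $\mathfrak q$, seen as a function on $\T_G$. A change of
symplectic basis multiplies it by a constant times the exponential of a
quadratic form.

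For $G=yQ+f$ we have $\T_G=\T\oplus\C$ by \eqref{T}, where
\[
Z=\begin{pmatrix}z&u\\{}^tu&s\end{pmatrix},\qquad\det Z=s\alpha-\beta .
\]
The cubics with exactly one node are those of this form with $Q$ and $X$ smooth.

\begin{lem}\label{nodal}
Near a one-nodal cubic $yQ+f$, choose a symplectic basis whose first $A$-cycle
is the vanishing cycle. Then the matrix of $A$-periods of the forms
$P\Omega/G^3$ is holomorphic and invertible, and $\Delta^{-1/8}\theta_G$ is
holomorphic. Its value at $yQ+f$ is
$e^{\kappa s}\varphi_1+e^{-\kappa s}\varphi_2$. Here $\kappa$ is a fixed nonzero
multiple of $\sqrt{\det Q}$, and each $\varphi_i$ is a translate of the theta
function of $JX$ times the exponential of an affine function on $\T$.
\end{lem}

\begin{proof}
The cycles orthogonal to the vanishing cycle $\gamma$ can be moved away from the
node $p$, so their periods are holomorphic in $G$. At the nodal cubic, the
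period over $\gamma$ is a fixed nonzero multiple of $P(p)/\sqrt{\det Q}$, by the
local computation on a quadric. The blow-up of $C_G$ at $p$ is
$\mathrm{Bl}_X\PP^5$, and $\gamma^\perp/\gamma=H_3(X)$. The quadrics with
$P(p)=0$ are $P=y\ell+P'$. The corresponding forms are the residues which
represent $y_1\ell+y_2P'\in E=H^{2,1}(X)$ in the Cayley construction
(\cite{Ko}). So the period matrix is block triangular and invertible. The rest
follows from the theta series. Since $\mathfrak q(\gamma)=1$, the first index
runs over $\frac12+\mathbb Z$, and only the values $\pm\frac12$ survive.
\end{proof}

Let $m_0$ be the order of $\theta_G$ at the origin for general $G$. We bound it
by degenerating to the Segre cubic; for cubic threefolds this degeneration was
studied in \cite{Gw}.

\begin{lem}\label{segre}
We have $m_0\le7$.
\end{lem}

\begin{proof}
The cubic $C_0=\{\sum_1^8x_i=\sum_1^8x_i^3=0\}$ has $35$ nodes $p_I$, given by
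the vectors $(\pm1,\dots,\pm1)$ of sum zero. Take a general smoothing $C_t$, and
let $\Lambda\subset H_5(C_t,\mathbb Z)$ be spanned by the vanishing cycles
$\gamma_I$. With suitable orientations, the period of $P\Omega/G_t^3$ over
$\gamma_I$ tends to $P(p_I)$ times a nonzero constant, independent of $I$ by
symmetry. The $p_I^2$ span a space of dimension $21$, the sum of the
representations of $\mathfrak S_8$ of types $(8)$ and $(6,2)$. As $\Lambda$ is
isotropic, it has rank $21$, and the $\gamma_I$ satisfy exactly the same linear
relations as the $p_I^2$.

We claim that $\Lambda$ is primitive, that is, that
$H_5(C_0)=H_5(C_t)/\Lambda$ is torsion free. Blowing up one node gives
$\mathrm{Bl}_{X_0}\PP^5$, where $X_0$ is a nodal $(2,3)$-threefold, and
$H_5(\mathrm{Bl}_{X_0}\PP^5)=H_3(X_0)$. Blowing up a node does not change the
torsion of the odd homology, since the exceptional quadric has free homology in
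even degrees only. So the torsion of $H_5(C_0)$ is that of
$H^3(\widetilde X_0)$, where $\widetilde X_0$ is the blow-up of the nodes. By
\cite{AM} it vanishes if $X_0$ is rational. The two spaces $\PP^3\subset C_0$
given by $x_i+x_{i+1}=0$ for $i$ odd, and for $i$ even (modulo $8$), meet only
at a node. Choosing this node, we get two disjoint planes in $X_0$. The
projection from the first has conics as fibres, and the second is a section. So
$X_0$ is rational and the claim follows.

Take a basis of $\Lambda$ as $A$-cycles. The theta series runs over the linear
forms $n$ on $\Lambda$ with all $n(\gamma_I)\in\frac12+\mathbb Z$, and the term
of index $n$ has order $\frac12\sum n(\gamma_I)^2$ in $t$. Hence
\[
\lim_{t\to0}t^{-35/8}\theta=\sum_{n\in\mathcal N}C_ne^{2\pi i\,n(\zeta)},\qquad
\mathcal N=\{n:\ n(\gamma_I)=\pm\tfrac12\ \ \forall I\},\quad C_n\ne0 .
\]
This function vanishes to order $\ge m_0$ at $0$. Since $\sum x_i^2$ takes the
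value $8$ at all the $p_I$, there is an $n_0\in\mathcal N$ with
$n_0(\gamma_I)=\frac12$ for all $I$.

The seven nontrivial characters of $(\mathbb Z/2)^3$ are pairwise orthogonal
nodes $p_1,\dots,p_7$. So $\sum_1^7p_j^2=8\,\mathrm{Id}$, while
$\sum_Ip_I^2=40\,\mathrm{Id}$ by invariance. Thus $\sum_I\gamma_I=5\gamma$,
where $\gamma=\gamma_1+\dots+\gamma_7$. For $n\in\mathcal N$ we have
$n(\gamma)\in\{-\frac72,\dots,\frac72\}$, and $n(\gamma)=\frac72$ only for
$n=n_0$. On the line $\C\gamma$ the limit is therefore a nonzero combination of
eight exponentials, and it vanishes to order at most $7$.
\end{proof}

\begin{prop}\label{fivefold}
If $C_G$ is smooth or has one node, then $\Delta^{-1/8}\theta_G$ is odd and its
initial form is a nonzero multiple of $\det Z$.
\end{prop}

\begin{proof}
We normalize $\theta_G$ as one does for the sigma function of a curve (see
\cite{BEL}). Choose $21$ quadrics that form, together with the partials of $G$,
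a basis of $\Sym^2\widetilde V^*$ of determinant one. Let $\varpi$ be the
determinant of their $A$-periods, and let $\Phi(G,Z)$ be the term of degree
$m_0$ of $\Delta^{-1/8}\varpi^{-1/2}\theta_G(Z)$. By the transformation formula,
$\Phi^8$ is single valued and $SL_7$-invariant. By Lemma \ref{nodal} it is
holomorphic at one-nodal cubics.

When $G$ is multiplied by $t$, the periods of $P\Omega/G^3$ are multiplied by
$t^{-3}$, $\varpi$ by $t^{-63-7}$ and $\Delta^{1/8}$ by $t^{56}$. So
$\Phi(tG,t^{-3}Z)=t^{-21}\Phi(G,Z)$, and $\Phi$ has degree $3m_0-21$ in $G$.

Fix a nondegenerate $Z$. The cubics with $Z\in\T_G$ are the harmonic ones. They
form a very ample linear system, whose members are smooth or one-nodal outside
codimension $2$. By Hartogs' theorem $\Phi^8(\cdot,Z)$ is an entire homogeneous
function on this vector space. It is nonzero, because $\det Z$ does not vanish
identically on the general $\T_G$. Hence $m_0\ge7$, and $m_0=7$ by Lemma
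\ref{segre}. Then $\Phi^8$ does not depend on $G$. It is an invariant of $Z$ of
degree $56$, so it is a nonzero multiple of $(\det Z)^8$.
\end{proof}

\begin{prop}\label{expansion}
Let $X$ be a smooth $(2,3)$-threefold. There is a function $\varphi$ on $\T$,
the product of a translate of the theta function of $JX$ and the exponential of
a polynomial of degree $\le2$, with the following expansion, where $\kappa\ne0$.
\begin{enumerate}
\item If $Q$ is smooth, $\varphi=\alpha-\kappa\beta+(\text{order}\ge8)$.
\item If $Q$ is singular, $\varphi=\alpha+\alpha_8+(\text{order}\ge10)$, with
$\alpha_8$ of degree $8$ and $\partial_w\alpha_8=\kappa\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The function of Lemma \ref{nodal} is odd, so it can be written
\begin{equation}\label{psi}
\psi=e^{\kappa s}\varphi(v)-e^{-\kappa s}\varphi(-v)
=2\sinh(\kappa s)\varphi^+(v)+2\cosh(\kappa s)\varphi^-(v),
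\end{equation}
where $\varphi^\pm$ are the even and odd parts of $\varphi$. Its initial form is
a nonzero multiple of $s\alpha-\beta$, and (1) follows.

(2) Let $G_0=yQ+f$ and trivialize the bundle $\T_G$ near $G_0$. In the space of
forms of degree $9$, fix a complement of the multiples of $\det Z$. For $G$ near
$G_0$, smooth or one-nodal, multiply $\Delta^{-1/8}\theta_G$ by a constant and
by the exponential of a quadratic form, so that the initial form is $\det Z$ and
the next term lies in this complement. This determines the resulting function
$\Phi_G$ uniquely, and it is holomorphic in $G$. By Hartogs' theorem it extends
to $G_0$.

Take smooth quadrics $Q_n\to Q$, and let $G_n$, $\psi_n$, $\varphi_n$,
$\kappa_n$ be the corresponding objects; note that $\kappa_n\to0$. We pass to
subsequences freely. Write $\varphi_n=e^{\ell_n}\theta_n(e_n+\cdot)$, with
$\ell_n$ linear and $e_n$ convergent. The function $\Phi_{G_0}$ has a zero at
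which $\partial_s\Phi_{G_0}\ne0$, since its initial form does. So the divisors
of the $\psi_n$ contain graphs $s=s_n(v)$, where the $s_n$ converge on a fixed
open subset of $\T$. There
\begin{equation}\label{graph}
\varphi_n(-v)=e^{2\kappa_ns_n(v)}\varphi_n(v).
\end{equation}
Taking logarithmic derivatives, we see that $\ell_n$ converges. The limit of
$\varphi_n$ is even, so it is a multiple of an even theta function with
characteristic $\vartheta$ of $JX$. Up to constants we can then write
$\varphi_n=e^{\mu_n}\vartheta_n(\eta_n+\cdot)$ with $(\mu_n,\eta_n)\to0$ in
$\T^*\oplus\T$, and
\[
\varphi_n^-=\mu_n\vartheta+\partial_{\eta_n}\vartheta+o(|\mu_n|+|\eta_n|).
\]
The linear map $(\mu,\eta)\mapsto\mu\vartheta+\partial_\eta\vartheta$ is
injective, and $\varphi_n^-=O(\kappa_n)$ by \eqref{graph}. So we can assume that
$(\mu_n,\eta_n)/\kappa_n\to(\mu,\eta)$. By \eqref{psi},
\[
\psi_n/2\kappa_n\longrightarrow s\vartheta+\mu\vartheta+\partial_\eta\vartheta .
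\]
This nonzero limit has the same divisor as $\Phi_{G_0}$. After scaling, its
initial form is $s\alpha-\beta$. Hence $\vartheta=\alpha+\alpha_8+\cdots$, with
$\partial_\eta\alpha=0$ and $\mu\alpha+\partial_\eta\alpha_8=-\beta$. By Lemma
\ref{planes}(4), $\eta\in\C w$. We have
\begin{equation}\label{bww}
\partial_w^2\beta=2(\adj z)(o,o)=2\,\partial_{o^2}\det z ,
\end{equation}
which is not zero on $L$ by Lemma \ref{planes}(1). As
$\partial_w^2(\mu\alpha)=0$, it follows that $\eta\ne0$. Multiplying $\vartheta$
by the exponential of a quadratic form removes the term $\mu\alpha$.
\end{proof}

\begin{cor}\label{indec}
For every smooth $(2,3)$-threefold, $JX$ is indecomposable.
\end{cor}

\begin{proof}
If $JX=J_1\times J_2$, then $\alpha$ is a product of polynomials on $T_0J_1$ and
$T_0J_2$. By Lemma \ref{planes}(4), $Q$ is singular and, say, $T_0J_2=\C w$.
Then $\alpha_8$ has degree $\le2$ in the direction $w$, against
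\eqref{bww}.
\end{proof}

\section{Hirota quartics and proof of the main Theorem}

Let $\cH\subset\Sym^4\T$ be the space of the quartics $P$ such that
$P(D)\,\theta\cdot\theta$ is a linear combination of $\theta^2$ and the
$D_iD_j\,\theta\cdot\theta$. It does not change if $\theta$ is translated, or
multiplied by the exponential of a polynomial of degree $\le2$. In particular it
depends only on the polarized variety $JX$.

By Corollary \ref{indec} the theta divisor is irreducible, so its Gauss map is
dominant. Hence $\theta^2$ and the $D_iD_j\,\theta\cdot\theta$ are linearly
independent, and the condition $P\in\cH$ is closed in families of
$(2,3)$-threefolds. Specializing Theorem \ref{hirota}, we obtain for
\emph{every} smooth $X$ and every $l\in V^*$ a subspace $K_l\subset\T$ with
\begin{equation}\label{Kl}
\dim K_l=13,\qquad c_l\cdot K_l\subset\cH,\qquad l\in\ker z(v)\ \ \forall v\in K_l .
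\end{equation}

We now bound $\cH$ from above. We work over $\C[\eps]$, $\eps^2=0$, and for
$a\in V$ we put $z^a=z+\eps(a\,{}^tu+u\,{}^ta)$.

\begin{lem}\label{local}
Let $P\in\cH$, $a\in V$, and let $\Pi\subset V^*$ have dimension $2$ or $3$.
Then $d=\det(z^a|_\Pi)$ satisfies $P(D)\,d\cdot d=0$.
\end{lem}

\begin{proof}
Call a polynomial $\phi$ a \emph{solution} if $P(D)\,\phi\cdot\phi=0$.
Translates and initial forms of solutions are solutions. For $\varphi$ as in
Proposition \ref{expansion}, $P(D)\,\varphi\cdot\varphi$ has order $\ge10$. So
$\alpha$ is a solution and, if $Q$ is smooth, $P(D)\,\alpha\cdot\beta=0$. If $Q$
is singular, the terms of degree $10$ give
\begin{equation}\label{ten}
2P(D)\,\alpha\cdot\alpha_8+P_2(D)\,\alpha\cdot\alpha=0
\quad\text{for some }P_2\in\Sym^2\T ,
\end{equation}
and applying $\partial_w$ we get again $P(D)\,\alpha\cdot\beta=0$. In both cases
\[
\alpha+\eps\beta=\det(z+\eps\,u\,{}^tu)
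\]
is a solution.

We can take $\Pi$ general. By Lemma \ref{planes}(1), a general
$v_0=(z_0,u_0)\in\T_\Pi$ has $\ker z_0=\Pi$, and there is a $v_1\in\T$ such that
$z(v_1)$ and $u_0{}^tu_0$ agree on $\Pi$. At the point $v_0-\eps v_1$, the
kernel of $z+\eps\,u\,{}^tu$ is a first order deformation $\Pi_\eps$ of $\Pi$.
The initial form of the determinant there is a unit times
$\det(z^{u_0}|_{\Pi_\eps})$, which is therefore a solution. Setting $\eps=0$, we
see that all the $d_\Pi$ are solutions, hence so is $d_{\Pi_\eps}$. The
condition on the coefficient of $\eps$ is linear, so by subtraction
$\det(z^{u_0}|_\Pi)$ is a solution. This condition is linear in $u_0|_\Pi$, and
we conclude by Lemma \ref{planes}(2).
\end{proof}

\begin{prop}\label{cubics}
Let $c\in\Sym^3\T$ satisfy $c\cdot K\subset\cH$ for a subspace $K\subset\T$ of
dimension $13$. There is an $m\in M^{-2}$ such that
\begin{equation}\label{m}
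c(y_2A_1,y_2A_2,A)=\langle y_2m,\,A_1A_2A\rangle\qquad
\forall A_1,A_2\in S^2,\ A\in E .
\end{equation}
\end{prop}

\begin{proof}
Let $c^a$ be the image of $c$ under $z^a$. It is a $\C[\eps]$-valued linear form
on $\Sym^3S^2=S_{(6)}\oplus S_{(4,2)}\oplus S_{(2,2,2)}$, where the summands are
Schur functors of $V^*$. We show that it vanishes on the last two. Lemma
\ref{local} says that $c^a(\partial_v\phi)=0$, for $v\in z^a(K)$ and for every
quartic $\phi(z)$ occurring as a coefficient of $d_\Pi(z'+z)d_\Pi(z'-z)$.

If $\dim\Pi=2$, then $\phi=d_\Pi^2$. By Lemma \ref{planes}(3), $c^a$ vanishes on
$d_\Pi\cdot\Sym^2\Pi$ for general $\Pi$. These spaces span $S_{(4,2)}$.

If $\dim\Pi=3$, write $z,z'$ as $3\times3$ matrices. The quartics are the
coefficients of
\[
2\det z\cdot\mathrm{tr}(z\adj z')-\mathrm{tr}(z'\adj z)^2 .
\]
The operator $\partial_{z'_{11}}\partial_{z'_{22}}-\frac14\partial_{z'_{12}}^2$
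transforms this into $(3-2)\,z_{33}\det z$. So we can take $\phi=A\,d_\Pi$ for
any $A\in\Sym^2\Pi$, and
\[
c^a(A\,\partial_vd_\Pi)+v(A)\,c^a(d_\Pi)=0 .
\]
The cubic $A\,\partial_vd_\Pi$ has no component in $S_{(6)}$. Its component in
$S_{(2,2,2)}$ is $\frac12v(A)d_\Pi$, by Schur's lemma and Euler's formula. Hence
$\frac32v(A)c^a(d_\Pi)=0$, so $c^a(d_\Pi)=0$ for general $\Pi$. These
determinants span $S_{(2,2,2)}$.

Thus $c^a(x_1x_2,x_3x_4,x_5x_6)$ is symmetric in $x_1,\dots,x_6\in V^*$. Setting
$\eps=0$, the same holds for $c(y_2x_1x_2,y_2x_3x_4,y_2x_5x_6)$. Now choose $a$
with $a(x_1)=1$ and $a(x_i)=0$ for $i>1$. The coefficient of $\eps$ shows that
$c(y_1x_2,y_2x_3x_4,y_2x_5x_6)$ is symmetric in $x_2,\dots,x_6$. So the left
side of \eqref{m} is a linear function $\bar c$ of the product
$A_1A_2A\in y_2S^6\oplus y_1S^5$.

Clearly $\bar c$ kills the multiples of the $\partial_pF$ and of $Q$. By Euler's
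formula it kills those of $y_2f$. Since
$y_1f\,\partial_pQ=f\,\partial_pF-y_2f\,\partial_pf$, it kills the multiples of
$y_1f\,\partial_pQ$. If $Q$ is singular it also kills $y_1f\,\partial_of$,
because $y_2\partial_of=0$ in $E$. In both cases it kills $y_1fS^2$. So $\bar c$
is a linear form on $M^3$, and by Lemma \ref{duality} it is given by an element
of $R^{2,-5}=y_2M^{-2}$.
\end{proof}

\begin{lem}\label{equal}
If $m=y_2l$ in Proposition \ref{cubics}, with $l\in V^*$, then $c=c_l$.
\end{lem}

\begin{proof}
The difference $c-c_l$ vanishes on $y_2S^2\cdot y_2S^2\cdot E$. If $Q$ is
smooth, $y_2S^2$ spans $E$ and we are done. Otherwise $c-c_l=w^2v'$ for some
$v'\in\T$, and we have to show that $v'=0$.

The vectors $v\in\T$ with $z(v)\in o\cdot V$ form a space of dimension $6$. If
$l\ne0$, those with $l\in\ker z(v)$ form a proper subspace of it, because
$\partial_of(o)\ne0$. On the other hand $\dim(K\cap K_l)\ge6$. So there is a $v$
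with $w^2v'v\in\cH$ and $z(v)\notin o\cdot V$; for $l=0$ we just take $v\in K$.
Equation \eqref{ten} becomes
\begin{equation}\label{ten2}
2\kappa\,D_{v'}D_v\,\alpha\cdot\partial_w\beta+P_2(D)\,\alpha\cdot\alpha=0 .
\end{equation}

Apply $\partial_w$, use \eqref{bww}, and take initial forms at a point where
$\ker z=\Pi$ is a general $2$-plane. We get
$D_{v'}D_v\,d_\Pi\cdot\partial_{o^2}d_\Pi=0$. If $(\ ,\ )$ is the polar form of
$d_\Pi$, this is the identity in $\Sym^2\Pi^*$
\[
(v,v')\,o^2=(o^2,v)\,v'+(o^2,v')\,v .
\]
Here $(o^2,o^2)=0$, and $(o^2,v)\ne0$ because $z(v)\notin o\cdot V$. Pairing
with $o^2$ gives $(o^2,v')=0$. So $z(v')|_\Pi$ is proportional to $o^2$ for
general $\Pi$. Then $z(v')\in\C o^2\cap L=0$, that is, $v'\in\C w$.

Suppose $v'\ne0$. Since
$D_v\det\cdot\,\partial_{o^2}\det=-\frac12D_vD_{o^2}\det\cdot\det$, equation
\eqref{ten2} says that $P'(D)\det\cdot\det$ vanishes on $L$, where
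\[
P'=z(P_2)+\kappa'\,o^2\cdot z(v)\in\Sym^2(\Sym^2V),\qquad\kappa'\ne0 .
\]
Taking initial forms, $P'(D)\,d_\Pi\cdot d_\Pi=0$. Write $d_\Pi=\frac12|x|^2$ in
three variables. The equation reads $\mathrm{tr}(P')|x|^2=2P'(x)$, and it forces
$P'=0$ on $\Sym^2(\Sym^2\Pi)$. These spaces span $\Sym^2S^2$, so $P'=0$.
Contracting with $\partial_of$, which kills $L$ but not $o^2$, we get $z(v)=0$,
a contradiction.
\end{proof}

\begin{proof}[Proof of the main Theorem \ref{main}]
We identify $JX$ with $JX'$, so that $\T$, $E$ and $\cH$ are common to both. We
identify $V^*$ and $V'^*$ with subspaces of $\Sym^3\T$ by means of the
Donagi--Markman cubics. For $x,x'\in V'^*$ we write $[x,x']\in E$ for the
element $y'_2xx'$ of the Jacobian ring of $X'$.

\emph{Step 1: $V^*=V'^*$.} By \eqref{Kl} for $X'$, Proposition \ref{cubics}
applies to all $c\in V'^*$ and gives a linear map $V'^*\to M^{-2}$. As $y_2V^*$
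is a hyperplane of $M^{-2}$, Lemma \ref{equal} shows that $H=V^*\cap V'^*$ has
dimension $\ge5$. Suppose that there is a $c\in V'^*\setminus V^*$. The
corresponding $m$ is not in $y_2V^*$.

For $x,x'\in H$ and $c'\in V'^*$ we have $x[x',c']=x'[x,c']=c'([x,x'])$ in
$\Sym^2\T$, by commutativity of the Jacobian ring of $X'$. By Lemma \ref{symm}
there is a linear map $j:V'^*\to M^{-2}$ with $[x,c']=x\,j(c')$. Since
$[\ ,\ ]$ is symmetric, the same Lemma shows that $j|_H$ is the multiplication
by a multiple of $y_2$. This multiple is not zero, and after rescaling $y_2'$ we
have $[x,x']=y_2xx'$ on $H$. Then
\[
c(y_2xx')=x[x',c]=xx'j(c).
\]
Comparing with \eqref{m}, we see that $y_2(j(c)-m)$ is orthogonal to
$H^2M^1=M^3$. So $j(c)=m$, by Lemma \ref{duality}.

Now apply Proposition \ref{cubics} with $X$ and $X'$ exchanged. It shows that
the quadrics
\[
[x,x']\cdot[c,c]-[x,c]\cdot[x',c]\in\Sym^2E
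\]
have zero contraction with all the cubics of $V^*$. So they annihilate $M^0$,
and they vanish in $R^{2,-2}$. This says that $xx'(y_2[c,c]-m^2)=0$ for all
$x,x'\in H$. Since $H^2M^0=M^2$, Lemma \ref{duality} gives $m^2=y_2[c,c]$ in
$R^{2,-4}$. But all the elements of $J^{2,-4}$ are divisible by $y_2$, and $m^2$
is not. This is a contradiction.

\emph{Step 2: $X\cong X'$.} By Step 1, $M^0=M'^0$ in $\Sym^2\T$ and the two
multiplications $V^*\otimes E\to M^0$ coincide. Applying Lemma \ref{symm} twice,
we get an isomorphism between the $S$-modules $M$ and $M'$ truncated in degrees
$\le0$. It is induced by a substitution $y_1\mapsto\kappa_1y_1+\ell y_2$,
$y_2\mapsto\kappa_2y_2$, which only changes the choice of the equations. So we
can assume $J^{1,0}=J'^{1,0}$.

We conclude with the Mather--Yau argument, as in \cite{Do}. Let $\mathcal G$ be
the group generated by $GL(V)$ and these substitutions. The space $J^{1,0}$ is
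the tangent space at $F$ to its $\mathcal G$-orbit, and it contains $F$ and
$F'$. At each point of the line through $F$ and $F'$ the tangent space to the
orbit is contained in $J^{1,0}$. Equality holds on a Zariski open subset
containing $F$ and $F'$. This connected subset is tangent to orbits of constant
dimension, so it lies in one orbit. Hence $X\cong X'$.

\emph{Step 3: $JX$ is not a Jacobian.} We know by Corollary \ref{indec} that
$JX$ is indecomposable. If it were a Jacobian, the KP equation (\cite{Du}) would
give $v^4\in\cH$ for all $v$ in the cone over the canonical curve. Choose such a
$v$ with $z(v)\ne0$. Lemma \ref{local} gives $d_\Pi(v)=0$ for all $2$-planes, so
$z(v)=p^2$ for some $p\in V$. Then $\alpha$ has degree $1$ and $\beta$ has
degree $\le3$ in the direction $v$, and
\[
0=D_v^4\,\alpha\cdot\beta=-4\,\partial_v\alpha\;\partial_v^3\beta .
\]
By Lemma \ref{planes}(4), $\partial_v^3\beta=0$. If $p$ and $u(v)$ were
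independent, $\partial_v^3\beta$ would be a nonzero multiple of the determinant
of $z$ on $\langle p,u(v)\rangle^\perp$. This does not vanish on $L$, which has
codimension $\le2$. So $v=(p^2,\mu p)$ for some $\mu\in\C$. By \eqref{T},
$Q(p)=0$ and $df_p=-\mu\,dQ_p$, so $X$ is singular at $p$, a contradiction.
\end{proof}

\end{document}
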